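\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\Fav}{F_{\mathrm{av}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Exact solitons of the dispersion-managed\\ nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nonlinear Schr\"odinger equation with periodic dispersion of zero mean. Dispersion-managed solitons have been constructed for its time average, which describes the equation only for a limited time. We prove that the equation itself has localized solutions that are time-periodic up to a phase. They exist for every mass-subcritical power and every nontrivial phase, with no smallness assumption, and for two-step dispersion maps this range of powers is sharp. For the cubic equation of fiber optics, the solitons decay exponentially in position and in frequency, and both even and odd ones exist. We also prove convergence to the averaged ground states, uniformly for all time, and, in the cubic case, stability of the set of ground states over exponentially long times.
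\end{abstract}

\section{Introduction}

\subsection{Derivation of the models}

This paper concerns the dispersion-managed nonlinear Schr\"odinger equation
\begin{equation}\label{ep}
i\partial_t u+\frac1\ep\, d\Big(\frac t\ep\Big)\Delta u+\gamma\Big(\frac t\ep\Big)|u|^{2\sigma}u=0,\qquad (t,x)\in\R\times\R^n. \tag{$\ep$-DM}
\end{equation}
Here $\ep,\sigma>0$. The functions $d\in L^1_{\rm loc}(\R)$ and $\gamma\in L^\infty(\R)$ are real and $1$-periodic, with $\gamma\ge0$ and $\gamma\not\equiv0$. We call $n=\sigma=1$ the \emph{optical case}. It models pulses in a line of fibers with alternating dispersion, $t$ being the distance along the line and $\gamma$ accounting for loss and amplification; see \cite{TBF}. The standard example is a \emph{two-step map}:
\[
(d,\gamma)=(d_+,\gamma_+)\ \text{on }(0,\tau),\quad (d,\gamma)=(d_-,\gamma_-)\ \text{on }(\tau,1),\qquad d_+>0>d_-,\quad\gamma_\pm>0 .
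\]
A \emph{soliton with phase $\mu$} is a nonzero solution $u\in C(\R,L^2)$ such that
\begin{equation}\label{per}
u(t+\ep)=e^{i\mu}u(t)\qquad\text{for all }t\in\R .
\end{equation}

Set $D(t):=\int_0^td(s)\,ds$ and $U(t):=e^{iD(t)\Delta}$. We are interested in zero mean dispersion, $D(1)=0$, so that $U$ is periodic. Writing the equation for $v(t)=U(t/\ep)^*u(t)$ and averaging over a period, one formally obtains the model of Gabitov and Turitsyn \cite{GT},
\begin{equation}\label{av}
i\partial_tv+\Fav(v)=0,\qquad \Fav(v):=\int_0^1U(\theta)^*\big(|U(\theta)v|^{2\sigma}U(\theta)v\big)\gamma(\theta)\,d\theta. \tag{A-DM}
\end{equation}
It conserves the mass $\|v\|_{L^2}^2$ and the quantity
\[
\cH[v]:=\int_0^1\!\!\int_{\R^n}|U(\theta)v|^{2\sigma+2}\,dx\,\gamma(\theta)\,d\theta .
\]
We define
\[
\Lambda:=\sup_{\|v\|_{L^2}=1}\cH[v],\qquad \cG:=\{Q:\|Q\|_{L^2}=1,\ \cH[Q]=\Lambda\}.
\]
Every \emph{ground state} $Q\in\cG$ gives a solution $e^{i\Lambda t}Q$ of \eqref{av}.

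\subsection{Previous results}

Pulses satisfying \eqref{per} to high accuracy were found numerically in the 1990s, also at zero mean dispersion \cite{NDFK}. Antisymmetric pulses were found in \cite{PB}. The rigorous theory has dealt with the averaged model. Ground states were constructed in \cite{ZGJT} for positive mean dispersion. For zero mean the variational problem is invariant under both translations and Galilean boosts, and the following is known.

\begin{theorem*}[\cite{Ku,EHL}]
In the optical case, let $\gamma=1$ and let $d$ be a two-step map of zero mean. Then $\cG\neq\emptyset$, and every $Q\in\cG$ decays exponentially, as does its Fourier transform.
\end{theorem*}

For regularity and for more general maps and nonlinearities, see \cite{St,HL,CHL}; for the spatially periodic problem, see \cite{HHMV}. Averaging theorems \cite{ZGJT,CL} compare the full equation with the averaged one on bounded time intervals as $\ep\to0$. They produce approximate solitons for a finite time.

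These results leave open whether \eqref{ep} itself has a soliton. To our knowledge, this was not known for any two-step map. Exactly periodic solutions have been obtained for a finite-dimensional approximation \cite{Ku2} and for a lattice analogue \cite{PP}, where the Laplacian is bounded.

If $D(1)\ne0$, the spectrum of the linear period map $U(1)$ is the whole unit circle, so $e^{i\mu}$ is always embedded in it. Asymptotic analysis then predicts that the pulses slowly radiate away \cite{YK,PY}. Zero mean is therefore the case in which exact solitons can be expected, and we settle the question in this case.

\subsection{Main results}

Our hypothesis is the following.
\begin{itemize}
\item[(A)] $0<\sigma<2/n$, $D(1)=0$, and the image under $D$ of the measure $\gamma(t)\,dt$ on $[0,1]$ has a density $\psi\in L^q(\R)$ for some $q>2/(2-n\sigma)$.
\end{itemize}
Conditions of this type are used for the averaged model in \cite{HL,CHL}. The density is bounded if $[0,1]$ splits into finitely many intervals on each of which $d$ has one sign and is bounded away from zero. In particular, (A) covers all two-step maps of zero mean. In the optical case it does not cover $d=\sin2\pi t$, $\gamma=1$. We write $\Sigma^1:=\{u\in H^1(\R^n):|x|u\in L^2\}$.

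\begin{thm}[Existence and nonexistence of solitons]\label{main1}\quad
\begin{enumerate}
\item[(i)] Assume (A). For every $\ep>0$ and every $\mu\in(0,2\pi)$, \eqref{ep} has a soliton $u\in C(\R,\Sigma^1)$ with phase $\mu$.
\item[(ii)] Let $\sigma\ge2/n$ and $(n-2)\sigma<2$. For a two-step map with $D(1)\le0$, \eqref{ep} has no soliton in $C(\R,\Sigma^1)$.
\end{enumerate}
\end{thm}

No parameter is small in (i), so the result is not confined to the regime where averaging is valid.

\begin{thm}[Shape of solitons]\label{main2}
Assume (A), and let $\ep>0$ and $\mu\in(0,2\pi)$.
\begin{enumerate}
\item[(i)] Every soliton with phase $\mu$ belongs to $C(\R,\Sigma^1)$. In the optical case there are $c,C>0$, depending on the soliton, such that for all $t,x,\xi\in\R$,
\[
|u(t,x)|\le Ce^{-c|x|},\qquad|\hat u(t,\xi)|\le Ce^{-c|\xi|}.
\]
\item[(ii)] In the optical case there are a soliton with phase $\mu$ that is even in $x$ and one that is odd in $x$.
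\end{enumerate}
\end{thm}

The last two theorems relate \eqref{ep} to \eqref{av} far beyond the averaging time.

\begin{thm}[Fast management limit]\label{main3}
Assume (A).
\begin{enumerate}
\item[(i)] For small $\ep$ there are solitons $u^\ep$ of \eqref{ep} with phase $\ep\Lambda$ such that
\[
\lim_{\ep\to+0}\ \inf_{Q\in\cG}\ \sup_{t\in\R}\big\|u^\ep(t)-e^{i\Lambda t}U(t/\ep)Q\big\|_{L^2}=0 .
\]
\item[(ii)] In the optical case there is $M_0>0$ such that \eqref{ep} has a soliton of mass exactly $M$ whenever $0<\ep M\le M_0$.
\end{enumerate}
\end{thm}

\begin{thm}[Stability over exponentially long times]\label{main4}
Assume (A) in the optical case. There are $c,C,\ep_0>0$ such that, if $\ep\le\ep_0$ and $\|u_0\|_{L^2}\le2$, the solution of \eqref{ep} with $u(0)=u_0$ satisfies
\begin{equation}\label{adiab}
\big|\cH[U(t/\ep)^*u(t)]-\cH[u_0]\big|\le C\ep\qquad\text{for }0\le t\le e^{c/\ep}.
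\end{equation}
Moreover, for every $\alpha>0$ there is $\delta>0$ such that $\ep\le\delta$ and $\dist_{L^2}(u_0,\cG)\le\delta$ imply
\[
\dist_{L^2}\big(U(t/\ep)^*u(t),\cG\big)\le\alpha\qquad\text{for }0\le t\le e^{c/\ep}.
\]
\end{thm}

Only $L^2$ data are needed here, in contrast with exponential averaging in Gevrey classes \cite{MS}. We do not prove uniqueness of the solitons, stability for all time, or the predicted nonexistence for $D(1)\neq0$ in the optical case.

Our starting point is the idea by which Kawakami \cite{Ka} treats the strong magnetic field limit of \cite{FMS}. A periodic linear flow gives no decay for large times. Nevertheless, Strichartz's estimate over a single period makes the averaged nonlinearity bounded without any derivative in the fast variables. For \eqref{av} such a bound goes back to \cite{ZGJT}. We apply the idea to the exact evolution over one period instead of its average. It shows that the linear problem with the boundary condition \eqref{per} has a Green operator bounded from $L^{(2\sigma+2)'}$ to $L^{2\sigma+2}$. In the optical case it also shows that the period map is analytic near $0$ in $L^2$.

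The Green operator is symmetric but indefinite. We handle it by the dual variational method \cite{CE,BCN}, in the spirit of the work of Ev\'equoz and Weth \cite{EW} on the Helmholtz equation. The regularity proof adapts an argument of Hale and Scheurle \cite{HS}. Odd solitons exist because two pulses with very different frequencies collide in every period and attract each other; a long-range attraction plays the same role for the Choquard equation in \cite{GVS}. Theorem \ref{main4} combines exponential averaging \cite{Ne,BG} with the stability argument of \cite{CaL}; compare \cite{BN}.

\medskip
\textbf{Organization of the paper.} Section \ref{Pre} contains the linear estimates and the compactness lemmas. Solitons are constructed in Section \ref{Ex}, where we also prove nonexistence. Theorem \ref{main2} is proved in Section \ref{Sh}, and Theorems \ref{main3} and \ref{main4} in Section \ref{Lim}. Section \ref{Ap} proves a lemma on symplectic maps close to the identity.

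\section{Preliminaries}\label{Pre}

\subsection{Notation}

If $u$ solves \eqref{ep} with $\ep=1$, then
\begin{equation}\label{scale}
u^\ep(t)=\ep^{-1/(2\sigma)}u(t/\ep)
\end{equation}
solves \eqref{ep}, and conversely. We therefore take $\ep=1$ unless stated otherwise. Hypothesis (A) is in force except in Section \ref{non}. Fix $A$ with $|D|\le A$.

Let $p:=2\sigma+2$ and $f(z):=|z|^{2\sigma}z$. The inverse of $f$ is $g(z):=|z|^{p'-2}z$. With $d\nu:=\gamma(t)\,dt$, put
\[
X:=L^p([0,1]\times\R^n,d\nu\,dx),\qquad X':=L^{p'}([0,1]\times\R^n,d\nu\,dx).
\]
The norm of $L^2(\R^n)$ and operator norms carry no subscript. The bracket $\la\cdot,\cdot\ra$ denotes both $\int\phi\bar\varphi\,dx$ and the pairing $\iint w\bar F\,d\nu\,dx$ between $X$ and $X'$. An operator $K:X'\to X$ is \emph{symmetric} if $\la KF_1,F_2\ra=\la F_1,KF_2\ra$. Convergence \emph{locally in measure} refers to $d\nu\,dx$ on bounded sets.

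Derivatives and analyticity are understood over $\R$. The map $f:X\to X'$ is $C^1$, and $f'(w)$ is symmetric for $\re\la\cdot,\cdot\ra$. In the optical case $f$ is a continuous cubic polynomial. The map $g:X'\to X$ is H\"older continuous.

\subsection{Basic estimates}

Define $(T\phi)(t):=U(t)\phi$ for $0\le t\le1$.

\begin{lemma}[Strichartz's estimate over one period]\label{str}
There is $\kappa>0$ such that $\|1_IT\phi\|_X\lesssim|I|^\kappa\|\phi\|$ for all intervals $I\subset[0,1]$.
\end{lemma}

\begin{proof}
Let $\Theta(a):=\|e^{ia\Delta}\phi\|_{L^p}^p$. The pair $(2p/(n\sigma),p)$ is admissible, so
\begin{equation}\label{Theta}
\|\Theta\|_{L^{2/(n\sigma)}(\R)}\lesssim\|\phi\|^p .
\end{equation}
The image of $1_I\,d\nu$ under $D$ has a density $\psi_I\le\psi$ with $\|\psi_I\|_{L^1}\lesssim|I|$. For $q_0=2/(2-n\sigma)\in(1,q)$ we get
\[
\|1_IT\phi\|_X^p=\int\psi_I\Theta\,da\lesssim\|\psi_I\|_{L^{q_0}}\|\phi\|^p .
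\]
Now interpolate between $L^1$ and $L^q$.
\end{proof}

Thus $\cH[\phi]=\|T\phi\|_X^p$, $\Lambda=\|T\|^p$ and $\Fav(\phi)=T^*f(T\phi)$. For $F\in X'$ set
\[
JF(t):=T^*(1_{[0,t]}F)=\int_0^tU(s)^*F(s)\,d\nu(s),\qquad RF(t):=U(t)JF(t).
\]
By Lemma \ref{str} and duality, $J$ is bounded from $X'$ to $C([0,1],L^2)$. Let $\cK$ be the closure, in the norm of operators from $X'$ to $X$, of the span of the operators $1_ITT^*1_{I'}$, where $I,I'$ are intervals.

\begin{lemma}\label{ret}
We have $R\in\cK$ and $R+R^*=TT^*$.
\end{lemma}

\begin{proof}
We use a dyadic decomposition as in \cite{CK}. Let $R_\ell:=\sum1_ITT^*1_{I'}$, summed over the dyadic intervals of length $2^{-\ell}$ with $I'$ to the left of $I$. Then $R_\ell F(t)=U(t)JF(2^{-\ell}\lfloor2^\ell t\rfloor)$, which tends to $RF(t)$ in $L^2$ uniformly in $t$. If $I^-$ and $I^+$ are the left and right halves of $I$, then
\[
R_{\ell+1}-R_\ell=\sum_{|I|=2^{-\ell}}1_{I^+}TT^*1_{I^-},\qquad TT^*-R_\ell-R_\ell^*=\sum_{|I|=2^{-\ell}}1_ITT^*1_I .
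\]
Each summand has norm $O(2^{-2\kappa\ell})$ by Lemma \ref{str}. The intervals are disjoint and $p\ge p'$, so each sum obeys the same bound. Both claims follow.
\end{proof}

A \emph{solution on $[0,1]$} is a function $u\in C([0,1],L^2)\cap X$ satisfying Duhamel's formula
\begin{equation}\label{duh}
u(t)=U(t)\big(u(0)+iJf(u)(t)\big).
\end{equation}
A solution on a longer interval is one whose integer time translates have this property. Solutions are determined by their data, because $R$ is bounded and $\|1_Iu\|_X$ is small for short intervals $I$. For small $u(0)\in L^2$, the contraction principle for $u=Tu(0)+iRf(u)$ gives a solution on $[0,1]$ with $\|u\|_X\lesssim\|u(0)\|$.

\subsection{Conservation and symmetry}

Let $\phi_j\in L^2$, $F_j\in X'$ and $w_j=T\phi_j+RF_j$ for $j=1,2$. Since $TT^*=R+R^*$,
\begin{equation}\label{green}
\la\phi_1+T^*F_1,\phi_2+T^*F_2\ra=\la\phi_1,\phi_2\ra+\la w_1,F_2\ra+\la F_1,w_2\ra .
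\end{equation}
The choice $\phi_j=u(0)$, $F_j=i1_{[0,t]}f(u)$ shows that solutions conserve the mass. Hence small solutions exist for all $t\ge0$.

For $z=(y,\eta)\in\R^{2n}$ let $W_z\phi(x):=e^{i\eta\cdot(x-y/2)}\phi(x-y)$. Then
\begin{equation}\label{weyl}
W_{z'}W_z=e^{i[z',z]}W_{z'+z},\qquad U(t)W_{(y,\eta)}U(t)^*=W_{(y+2D(t)\eta,\,\eta)},
\end{equation}
where $[z',z]:=(\eta'\cdot y-\eta\cdot y')/2$. Define
\[
(G_zF)(t):=W_{(y+2D(t)\eta,\,\eta)}F(t).
\]
These operators are isometries of $X$ and $X'$, are strongly continuous in $z$, and preserve the pairing. They commute with $f$ and $g$. Moreover $G_zT=TW_z$ and $JG_z=W_zJ$, so $G_z$ commutes with every $K\in\cK$. The reflection $(SF)(t,x):=F(t,-x)$ also commutes with $f$, $g$ and $\cK$, and $SG_z=G_{-z}S$.

\subsection{Compactness}

We use two known results. The first is local smoothing \cite{CS}: for $\chi\in C_c^\infty(\R^n)$,
\begin{equation}\label{ls}
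\int_{-A}^A\|\chi e^{ia\Delta}\phi\|_{H^{1/2}}^2\,da\lesssim\|\phi\|^2 .
\end{equation}
The second is the $L^2$ profile decomposition \cite{MV,CaK,BV}; see also \cite[Section 4]{KV}. Let $\delta_\lambda\varphi:=\lambda^{-n/2}\varphi(\cdot/\lambda)$. Every bounded sequence $(\phi_k)$ in $L^2$ has a subsequence for which there are $\varphi^j\in L^2$ and operators $\Gamma_k^j=W_{z_k^j}\delta_{\lambda_k^j}e^{ia_k^j\Delta}$ with $(\Gamma_k^j)^{-1}\phi_k\wto\varphi^j$ and
\begin{equation}\label{prof}
\lim_{N\to\infty}\limsup_{k\to\infty}\Big\|e^{ia\Delta}\Big(\phi_k-\sum_{j\le N}\Gamma_k^j\varphi^j\Big)\Big\|_{L^{2+4/n}(\R\times\R^n)}=0 .
\end{equation}

\begin{lemma}\label{cpt}
Let $K\in\cK$, and let $(F_k)$ be bounded in $X'$.
\begin{enumerate}
\item[(i)] If $F_k\wto0$, then $KF_k\to0$ locally in measure.
\item[(ii)] If $G_{z_k}F_k\wto0$ for every sequence $(z_k)$, then $\|KF_k\|_X\to0$.
\item[(iii)] If $K$ is symmetric and $w\in X$, then $Kf'(w)$ is a compact operator on $X$.
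\end{enumerate}
\end{lemma}

\begin{proof}
By approximation, in (i) and (ii) it suffices to treat $T\phi_k$, where $\phi_k=T^*1_{I'}F_k$.

(i) Here $\phi_k\wto0$, so $\chi e^{ia\Delta}\phi_k\to0$ in $H^{-1/2}$ for each $a$. Dominated convergence and interpolation with \eqref{ls} show that the uniformly bounded functions $\|\chi e^{ia\Delta}\phi_k\|^2$ tend to zero in $L^1(-A,A)$. Therefore their integrals against $\psi\in L^1$ tend to zero. This says that $\chi T\phi_k\to0$ in $L^2(d\nu\,dx)$.

(ii) Here $W_{z_k}\phi_k\wto0$ for every $(z_k)$. Put $\|\phi\|_*:=\|e^{ia\Delta}\phi\|_{L^p([-A,A]\times\R^n)}$. Since $1\le q'<2/(n\sigma)$, H\"older's inequality and \eqref{Theta} give $\|T\phi\|_X\lesssim\|\phi\|_*^\theta\|\phi\|^{1-\theta}$ for some $\theta>0$. It is thus enough to show that every subsequence has a further subsequence with $\|\phi_k\|_*\to0$.

Apply the profile decomposition. Its remainders are bounded in $L^2$ as $k\to\infty$, uniformly in $N$, by the decoupling of mass. As $2<p<2+4/n$, interpolation shows that \eqref{prof} also holds for $\|\cdot\|_*$. So we need only prove $\|\Gamma_k^j\varphi^j\|_*\to0$ for fixed $j$. We drop $j$ and assume that $\lambda_k\to\lambda\in[0,\infty]$ and that $a_k$ converges in $[-\infty,\infty]$.

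If $0<\lambda<\infty$ and $a_k$ is bounded, our hypothesis forces $\varphi=0$. In the other cases we may take $\varphi$ in the Schwartz class, by density. Then
\[
\|\Gamma_k\varphi\|_*^p\lesssim\lambda_k^{-n\sigma}\int_{-A}^A\big(1+|a_k+a\lambda_k^{-2}|\big)^{-n\sigma}\,da .
\]
This tends to zero if $\lambda=\infty$, and also if $0<\lambda<\infty$ and $|a_k|\to\infty$. If $\lambda=0$, it is $O\big(\lambda_k^{\min(n\sigma,\,2-n\sigma)}|\log\lambda_k|\big)$, which tends to zero because $n\sigma<2$.

(iii) By Schauder's theorem it suffices to show that the real transpose $f'(w)K$ is compact on the reflexive space $X'$. Let $F_k\wto0$. By (i), $|KF_k|^{p'}\to0$ locally in measure. These functions are bounded in $L^{p-1}$, so they tend to zero weakly there. Testing against $|w|^{2\sigma p'}\in L^{(p-1)'}$ gives $\|f'(w)KF_k\|_{X'}\to0$.
\end{proof}

\section{Solitons of \eqref{ep}}\label{Ex}

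\subsection{The case $\sigma<2/n$}

Fix $\mu\in(0,2\pi)$. Since $U(1)$ is the identity, a solution of \eqref{duh} satisfies $u(1)=e^{i\mu}u(0)$ exactly when $(e^{i\mu}-1)u(0)=iT^*f(u)$. In that case
\begin{equation}\label{rep}
U(t)^*u(t)=\frac{i}{e^{i\mu}-1}T^*f(u)+iJf(u)(t),\qquad0\le t\le1 .
\end{equation}
By Lemma \ref{ret} and the identity $i/(e^{i\mu}-1)=\frac12\cot\frac\mu2-\frac i2$, it follows that
\begin{equation}\label{fix}
u=K_\mu f(u),\qquad K_\mu:=\frac12\cot\Big(\frac\mu2\Big)TT^*+\frac i2(R-R^*).
\end{equation}
Conversely, let $u\in X\setminus\{0\}$ solve \eqref{fix}. Then \eqref{rep} defines a representative of $u$ that solves \eqref{duh} and extends to a soliton by \eqref{per}.

The operator $K_\mu$ is symmetric and belongs to $\cK$. For any such operator $K$, let
\[
m(K):=\sup\{\la KF,F\ra:\|F\|_{X'}=1\}.
\]

\begin{lemma}\label{pos}
We have $m(K_\mu)>0$ for every $\mu\in(0,2\pi)$.
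\end{lemma}

\begin{proof}
Let $\bar\gamma:=\nu([0,1])$ and $\vartheta(t):=\nu([0,t])/\bar\gamma$. Take a Schwartz function $\phi\ne0$ and put $F(t):=e^{i\mu\vartheta(t)}U(t)\phi$. Then $F\in X'$ and $iJF(t)=\bar\gamma\mu^{-1}(e^{i\mu\vartheta(t)}-1)\phi$. Since $K_\mu=i(e^{i\mu}-1)^{-1}TT^*+iR$, we obtain $K_\mu F=\bar\gamma\mu^{-1}F$. Hence $\la K_\mu F,F\ra>0$.
\end{proof}

The next proposition is stated so that it also applies to the parity classes $V_\pm:=\{F\in X':SF=\pm F\}$.

\begin{prop}\label{max}
Let $K\in\cK$ be symmetric, and let $V$ be one of $X'$, $V_+$, $V_-$. Suppose that
\[
m_V:=\sup\{\la KF,F\ra:F\in V,\ \|F\|_{X'}=1\}>0,
\]
and let $(F_k)$ be a maximizing sequence. Along a subsequence there are $z_k$ such that $G_{z_k}F_k\wto F$, where
\begin{equation}\label{EL}
KF=m_V\,g(F),\qquad\|F\|_{X'}^{2-p'}\ge m_V/m(K).
\end{equation}
If $V=X'$, the convergence is strong and $F$ is a maximizer.
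\end{prop}

\begin{proof}
The function $\Phi(F):=m_V\|F\|_{X'}^2-\la KF,F\ra$ is nonnegative on $V$, and $\Phi(F_k)\to0$. Its derivative
\[
\Phi'(F)h=2\re\big\la m_V\|F\|_{X'}^{2-p'}g(F)-KF,\,h\big\ra
\]
is uniformly continuous on bounded sets. For $h\in V$ with $\|h\|_{X'}=s$ we thus have
\[
0\le\Phi(F_k+h)\le\Phi(F_k)+\Phi'(F_k)h+o(s),
\]
uniformly in $k$. Letting $k\to\infty$ and then $s\to0$, we see that the norm of $\Phi'(F_k)$ on $V$ tends to zero. Since $K$ and $g$ preserve parity, this gives
\begin{equation}\label{PS}
\|KF_k-m_V\,g(F_k)\|_X\to0 .
\end{equation}

In particular $\|KF_k\|_X\to m_V>0$. By Lemma \ref{cpt}(ii), there are $z_k$ such that $\tilde F_k:=G_{z_k}F_k\wto F\ne0$ along a subsequence. Property \eqref{PS} also holds for $\tilde F_k$. Together with Lemma \ref{cpt}(i), it shows that $g(\tilde F_k)\to KF/m_V$ locally in measure. Hence $\tilde F_k\to f(KF/m_V)$ locally in measure. This limit must equal the weak limit $F$, which proves the equation in \eqref{EL}. Pairing the equation with $F$ gives
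\[
m_V\|F\|_{X'}^{p'}=\la KF,F\ra\le m(K)\|F\|_{X'}^2,
\]
which is the inequality in \eqref{EL}.

If $V=X'$, this inequality reads $\|F\|_{X'}\ge1$, because $p'<2$. Uniform convexity of $X'$ then yields strong convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}-(i)]
Let $m_\mu:=m(K_\mu)$. Lemma \ref{pos} and Proposition \ref{max} give a maximizer $F_\mu$ with $K_\mu F_\mu=m_\mu g(F_\mu)$. Then
\begin{equation}\label{umu}
u_\mu:=m_\mu^{-1/(2\sigma)}g(F_\mu)
\end{equation}
is a nonzero solution of \eqref{fix}, and hence a soliton. It belongs to $C(\R,\Sigma^1)$ by Theorem \ref{main2}-(i), which is proved independently in Section \ref{loc}.
\end{proof}

\subsection{The case $\sigma\ge2/n$}\label{non}

\begin{proof}[Proof of Theorem \ref{main1}-(ii)]
Let $u\in C(\R,\Sigma^1)$ be a solution satisfying \eqref{per}, and put
\[
P(t):=\frac{\|u(t)\|_{L^p}^p}{\sigma+1},\qquad B(t):=\im\int\bar u\,x\cdot\nabla u\,dx .
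\]
On each of $[0,\tau]$ and $[\tau,1]$, $u$ solves an energy-subcritical equation with constant coefficients. By the standard theory \cite[Chapters 4 and 6]{Caz}, the mass and the energy $E_\pm:=d_\pm\|\nabla u\|^2-\gamma_\pm P$ are constant on the respective interval, and the virial identity holds:
\[
B'=2E_\pm-(n\sigma-2)\gamma_\pm P .
\]
We integrate over $[0,1]$ and evaluate both energies at $t=\tau$. Since $B(1)=B(0)$,
\[
0=2D(1)\|\nabla u(\tau)\|^2-2P(\tau)\int_0^1\gamma\,dt-(n\sigma-2)\int_0^1\gamma P\,dt .
\]
All three terms are nonpositive. Thus $u(\tau)=0$, and $u\equiv0$ by conservation of mass.
\end{proof}

\section{Shape of solitons}\label{Sh}

\subsection{Proof of Theorem \ref{main2}-(i)}\label{loc}

Let $u$ be a soliton and put $N(w):=K_\mu f(w)$. Then $N(G_zu)=G_zu$ for every $z$. We show that this forces $z\mapsto G_zu$ to be as regular as $N$.

Let $\chi_\delta(z):=(\pi\delta)^{-n}e^{-z\cdot z/\delta}$ on $\R^{2n}$, and $P_\delta w:=\int\chi_\delta(z')G_{z'}w\,dz'$. The operators $P_\delta$ are contractions on $X$ and tend strongly to the identity as $\delta\to0$. By Lemma \ref{cpt}(iii), $N'(u)$ is compact, so we can fix $\delta$ with
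\[
\|(1-P_\delta)N'(u)\|\le\tfrac12 .
\]
By \eqref{weyl},
\[
P_\delta G_zu=\int\chi_\delta(z'-z)\,e^{i[z',z]}\,G_{z'}u\,dz' ,
\]
and the right-hand side extends to an entire $X$-valued function of $z$. Consider
\[
\Psi(z,w):=w-(1-P_\delta)N(w)-P_\delta G_zu .
\]
This map is $C^1$, and it is real analytic in the optical case. We have $\Psi(z,G_zu)=0$, the derivative $\partial_w\Psi(0,u)$ is invertible, and $z\mapsto G_zu$ is continuous. By the implicit function theorem and its uniqueness statement, $z\mapsto G_zu\in X$ is $C^1$ near $0$, and real analytic in the optical case.

Let $v(t):=U(t)^*u(t)$. By \eqref{rep},
\[
W_zv=i(e^{i\mu}-1)^{-1}T^*f(G_zu)+iJf(G_zu).
\]
Hence $z\mapsto W_zv\in C([0,1],L^2)$ has the same regularity. For the coordinate vectors $e_j$, \eqref{weyl} gives
\[
e^{isx_j}u(t)=U(t)W_{s(-2D(t)e_j,\,e_j)}v(t),\qquad u(t,\cdot-se_j)=U(t)W_{s(e_j,\,0)}v(t).
\]
Differentiating at $s=0$, we obtain $x_ju,\ \partial_ju\in C([0,1],L^2)$. With \eqref{per}, this gives $u\in C(\R,\Sigma^1)$.

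In the optical case, analyticity and $|D|\le A$ give
\[
\|x^ku(t)\|+\|\partial_x^ku(t)\|\le C^{k+1}k!\qquad\text{for all }k\text{ and }t.
\]
So $e^{2c|x|}u(t)$ and $e^{2c|\xi|}\hat u(t)$ are bounded in $L^2$ for some $c>0$. The pointwise bounds follow on applying $|h(x)|^2\le2\|h'\|\,\|h\|_{L^2(|\cdot|\ge|x|)}$ to $u(t)$ and to $\hat u(t)$. \qed

\subsection{Proof of Theorem \ref{main2}-(ii)}

Here $p=4$ and $p'=4/3$. Fix a sign $\varsigma=\pm1$, and write $V=V_\varsigma$, $K=K_\mu$ and $m=m_\mu$. Two infinitely distant copies of a maximizer give the value $m/\sqrt2$. We first show that it can be exceeded in $V$.

\medskip\noindent
\underline{Step 1: $m_V>m/\sqrt2$.}\quad
Let $F=F_\mu$ and $w=g(F)$. Since $w$ is a multiple of a soliton, $|w(t,x)|\lesssim e^{-c|x|}$. Put $E_z:=G_zF+\varsigma SF$, so that $G_{-z/2}E_z\in V$. Define $s=s(y,\eta)$ and $r=r(y,\eta)$ by
\[
\|E_z\|_{X'}^{4/3}=2(1-s),\qquad\la KE_z,E_z\ra=2m(1+r).
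\]
Thus $r=\varsigma\re\la G_zw,SF\ra$. It suffices to find $z$ with $1+r>(1-s)^{3/2}$. We do this by integrating in $y$ for large $\eta$.

With $x':=x-y-2D(t)\eta$ we have
\[
E_z(t,x)=e^{i\theta}a+b,\qquad\theta:=\frac{\eta(x+x')}2,\quad a:=F(t,x'),\quad b:=\varsigma F(t,-x).
\]
Since $\big||e^{i\theta}a+b|^{4/3}-|a|^{4/3}-|b|^{4/3}\big|\lesssim|ab|^{2/3}$, the decay of $w$ gives
\[
|s(y,\eta)|\lesssim\int_0^1 e^{-c|y+2D(t)\eta|}\,d\nu(t).
\]
By Fubini's theorem and by (A), respectively,
\begin{equation}\label{s}
\int|s|\,dy\lesssim1,\qquad\sup_y|s|\lesssim|\eta|^{-1/q'} .
\end{equation}
By concavity of the power $2/3$,
\[
|e^{i\theta}a+b|^{4/3}\le(|a|^2+|b|^2)^{2/3}+\tfrac43(|a|^2+|b|^2)^{-1/3}\re(e^{i\theta}a\bar b).
\]
When integrating in $y$, we use $(t,x,x')$ as variables. In these variables $a$ and $b$ do not depend on $\eta$. The last term above is $O(|ab|^{2/3})$, hence integrable, and its integral tends to zero by the Riemann--Lebesgue lemma. Therefore
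\[
\liminf_{\eta\to\infty}\int2s\,dy\ge\iiint\Big(|a|^{4/3}+|b|^{4/3}-(|a|^2+|b|^2)^{2/3}\Big)\,dx\,dx'\,d\nu>0 .
\]
The same change of variables gives $\int r\,dy\to0$. By \eqref{s}, as $\eta\to\infty$,
\[
\int\big(1+r-(1-s)^{3/2}\big)\,dy=\frac32\int s\,dy+o(1).
\]
This is positive for large $\eta$, so the integrand is positive for some $y$.

\medskip\noindent
\underline{Step 2: compactness in $V$.}\quad
Let $F_k$, $z_k$ and $F$ now be given by Proposition \ref{max} for $V$, and put $w=g(F)$. Step 1 and \eqref{EL} give
\[
\beta:=\|F\|_{X'}^{4/3}=\|w\|_X^4>\tfrac12 .
\]
Suppose that $|z_k|\to\infty$. For each $\rho>0$, hypothesis (A) implies $\nu\{t\in[0,1]:|y_k+2D(t)\eta_k|\le\rho\}\to0$. Hence $G_{2z_k}Sw\to0$ locally in measure. Put $w_k:=(1+\varsigma S)G_{-z_k}w$. The Brezis--Lieb lemma gives
\[
\|w_k\|_X^4=\|w+\varsigma G_{2z_k}Sw\|_X^4\to2\beta .
\]
On the other hand, $F_k\in V$ implies $\la F_k,w_k\ra=2\la G_{z_k}F_k,w\ra\to2\beta$. H\"older's inequality yields $2\beta\le(2\beta)^{1/4}$, which contradicts $\beta>1/2$.

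Thus $z_k\to z$ along a subsequence, and $F_k\wto G_{-z}F$. This limit lies in $V$, is nonzero, and solves the equation in \eqref{EL}. As in \eqref{umu}, $m_V^{-1/2}g(G_{-z}F)$ is a soliton with the required parity. \qed

\section{Fast management limit}\label{Lim}

Note that $m(TT^*)=\|T\|^2>0$. For $K=TT^*$, Proposition \ref{max} gives the compactness of maximizing sequences for the averaged problem (cf.\ \cite{Ku,HL}), in the following form.

\begin{lemma}\label{gs}
\begin{enumerate}
\item[(i)] If $\|F_k\|_{X'}=1$ and $\|T^*F_k\|\to\|T\|$, then $\dist_{L^2}(T^*F_k/\|T\|,\cG)\to0$.
\item[(ii)] If $\|\phi_k\|\to1$ and $\cH[\phi_k]\to\Lambda$, then $\dist_{L^2}(\phi_k,\cG)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Every subsequence has a further one with $G_{z_k}F_k\to F$, where $F$ is a maximizer and $TT^*F=\|T\|^2g(F)$. Then $Q:=T^*F/\|T\|$ satisfies $\|Q\|=1$ and $\|TQ\|_X=\|T\|$, so $Q\in\cG$. The claim follows because $\cG$ is invariant under $W_z$.

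(ii) Put $F_k:=f(T\phi_k)/\|T\phi_k\|_X^{p-1}$. Then $\|F_k\|_{X'}=1$ and $\la T^*F_k,\phi_k\ra=\|T\phi_k\|_X\to\|T\|$. Hence $\|T^*F_k\|\to\|T\|$ and $T^*F_k/\|T\|-\phi_k\to0$ in $L^2$. Now apply (i).
\end{proof}

\subsection{Proof of Theorem \ref{main3}}

By \eqref{fix}, $\mu K_\mu$ extends to a real analytic operator-valued function on $(-2\pi,2\pi)$, equal to $TT^*$ at $\mu=0$. Therefore $\mu m_\mu\to\|T\|^2$ and $\|T^*F_\mu\|\to\|T\|$ as $\mu\to+0$.

(i) Take $\mu=\ep\Lambda$, and define $u^\ep$ from $u_\mu$ by \eqref{scale}. By \eqref{rep} and \eqref{umu}, uniformly for $0\le t\le\ep$,
\begin{align*}
e^{-i\Lambda t}U(t/\ep)^*u^\ep(t)&=\Lambda^{\frac1{2\sigma}}(\mu m_\mu)^{-1-\frac1{2\sigma}}\big(T^*F_\mu+O(\mu)\big)\\
&=T^*F_\mu/\|T\|+o(1)\qquad\text{in }L^2 .
\end{align*}
The left-hand side is $\ep$-periodic by \eqref{per}, so this holds uniformly for $t\in\R$. Lemma \ref{gs}(i) gives the claim.

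(ii) In the optical case, $u=\mu^{1/2}w$ solves \eqref{fix} if and only if
\begin{equation}\label{branch}
w-\mu K_\mu f(w)=0 .
\end{equation}
By Proposition \ref{max} for $TT^*$, there are $\mu_k\to+0$ and $z_k$ such that the solutions $(\mu_km_{\mu_k})^{-1/2}G_{z_k}g(F_{\mu_k})$ of \eqref{branch} converge in $X$ to some $w_0\ne0$. Since $w_0=TT^*f(w_0)$, we have $T^*f(w_0)\ne0$.

The left-hand side of \eqref{branch} is real analytic in $(\mu,w)$. Its derivative in $w$ at $(0,w_0)$ is Fredholm by Lemma \ref{cpt}(iii). The Lyapunov--Schmidt reduction therefore identifies the solutions near $(0,w_0)$ with a finite-dimensional real analytic set, with $\mu$ as one coordinate. The point $(0,w_0)$ lies in the closure of the part where $\mu>0$.

By the curve selection lemma \cite{Lo}, a point in the closure of a semianalytic set is the endpoint of a continuous arc in that set. So there is a continuous curve of solutions $(\mu(s),w(s))$ starting at $(0,w_0)$, with $\mu(s)>0$ for $s>0$. By \eqref{rep}, the corresponding soliton has mass
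\[
\mu(s)^3\,|e^{i\mu(s)}-1|^{-2}\,\|T^*f(w(s))\|^2 .
\]
This is continuous and positive for small $s>0$, and it tends to zero as $s\to0$. Hence it takes every value in some interval $(0,M_0]$. The scaling \eqref{scale} divides the mass by $\ep$. \qed

\subsection{Proof of Theorem \ref{main4}}

For $\ep=1$ and small $\phi\in L^2$, the period map is
\[
\Pi(\phi):=\phi+iT^*f(u),\qquad u=T\phi+iRf(u).
\]
Regard $L^2$, $X$ and $X'$ as real spaces and complexify them. The operators $T$, $iR$, $iT^*$ and the cubic polynomial $f$ extend to the complexifications. The Picard iterates for $u$ are polynomials in $\phi$, and they converge uniformly on a small complex ball. Hence $\Pi$ is holomorphic on this ball, and
\[
\Pi(\phi)=\phi+i\Fav(\phi)+O(\|\phi\|^5).
\]

Next, $\Pi$ preserves the form $\omega(\phi_1,\phi_2):=\im\la\phi_1,\phi_2\ra$. Indeed, $\Pi'(\phi)\phi_j=\phi_j+T^*F_j$, where $F_j=if'(u)w_j$ and $w_j=T\phi_j+RF_j$. By \eqref{green}, the change in $\omega$ equals
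\[
-\re\la w_1,f'(u)w_2\ra+\re\la f'(u)w_1,w_2\ra=0 .
\]

We apply Lemma \ref{nei} below with $Y=i\Fav$ and $\rho=2\sqrt\ep$. Note that $\omega(Y(\phi),\phi)=\cH[\phi]$. Let $u$ now solve \eqref{ep} with $\|u_0\|\le2$. By \eqref{scale} we have $\sqrt\ep\,u(k\ep)=\Pi^k(\sqrt\ep\,u_0)$, and conservation of mass keeps these points in the ball of radius $\rho$. Consequently
\[
\ep^2\big|\cH[u(k\ep)]-\cH[u_0]\big|\lesssim\ep^3+k\,e^{-c_1/(4\ep)} .
\]
For $k\ep\le t\le(k+1)\ep$, formula \eqref{duh} gives $\|U(t/\ep)^*u(t)-u(k\ep)\|\lesssim\ep$. Since $\cH$ is Lipschitz on bounded subsets of $L^2$, \eqref{adiab} follows with $c=c_1/8$.

Finally, suppose $\ep\le\delta$ and $\dist_{L^2}(u_0,\cG)\le\delta$. For $0\le t\le e^{c/\ep}$, the function $v=U(t/\ep)^*u(t)$ satisfies $\big|\|v\|-1\big|\le\delta$ and $|\cH[v]-\Lambda|\lesssim\delta$. By Lemma \ref{gs}(ii), $\dist_{L^2}(v,\cG)\le\alpha$ once $\delta$ is small enough. \qed

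\section{Appendix}\label{Ap}

The following is a Hilbert space version of a theorem of Neishtadt \cite{Ne}; see also \cite{BG}. The proof uses the interpolating vector fields of Gelfreich and Vieiro \cite{GV}.

\begin{lemma}\label{nei}
Let $\omega$ be a bounded antisymmetric bilinear form on a real Hilbert space. Let $\Pi$ be a map defined near $0$ that preserves $\omega$ and extends holomorphically to a ball of the complexified space. Suppose that $\Pi(\phi)=\phi+Y(\phi)+O(\|\phi\|^5)$ there, with $Y$ a homogeneous cubic polynomial.

Then there are $c_1,C>0$ such that for every small $\rho>0$ there is a function $H$ satisfying, for all real $\phi$ with $\|\phi\|\le\rho$,
\[
\big|H(\phi)-\tfrac14\omega(Y(\phi),\phi)\big|\le C\rho^6,\qquad|H(\Pi(\phi))-H(\phi)|\le Ce^{-c_1/\rho^2}.
\]
\end{lemma}

\begin{proof}
The operation $h\mapsto h\circ\Pi-h$ raises the order of vanishing at $0$ by at least two. Applying it $k$ times to the identity map, we get
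\[
\Delta_k:=\sum_{j=0}^k(-1)^{k-j}\binom kj\Pi^j=O(\|\phi\|^{2k+1}).
\]

\noindent\underline{A formal invariant.}\quad
For $s\in\R$ define the formal power series $\Pi^s:=\sum_{k\ge0}\binom sk\Delta_k$. For integers $s\ge0$ it is the Taylor series of the $s$-th iterate, and each of its homogeneous parts is a polynomial in $s$. Hence the identities $\Pi^s\circ\Pi=\Pi\circ\Pi^s$ and $(\Pi^s)^*\omega=\omega$ hold formally for all $s$. Differentiating at $s=0$, we find that
\[
Z:=\sum_{k\ge1}\frac{(-1)^{k-1}}k\Delta_k
\]
satisfies $Z\circ\Pi=\Pi'Z$ and $\omega(Z'a,b)+\omega(a,Z'b)=0$. So the formal one-form $\omega(Z,\cdot)$ is invariant under $\Pi$ and closed. Its primitive
\[
H_\infty(\phi):=\int_0^1\omega(Z(s\phi),\phi)\,ds
\]
then satisfies $H_\infty\circ\Pi=H_\infty$. Let $H_N$ be obtained by keeping only the terms $k\le N$ in $Z$. It is holomorphic near $0$, and $H_N\circ\Pi-H_N$ vanishes at $0$ to order at least $2N$.

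\medskip\noindent\underline{Estimates.}\quad
Let $B(r)$ be the complex ball of radius $r$, and put $r_k:=b/\sqrt k$. Since $\|\Pi(\phi)-\phi\|\lesssim\|\phi\|^3$, we can fix $b>0$ so small that $\Pi^j$ maps $B(r_k)$ into $B(2r_k)$ for all $0\le j\le k$. Then $\|\Delta_k\|\le2^{k+1}r_k$ on $B(r_k)$. It follows that $|H_N|\lesssim2^N$ on $B(r_N)$, and that $|H_N\circ\Pi-H_N|\lesssim2^N$ on $B(r_N/2)$.

Choose $N:=\lfloor b^2/(16\rho^2)\rfloor$, so that $\rho\le r_N/4$, and put $H:=H_N$. For $\|\phi\|\le\rho$, the Schwarz lemma on the complex line through $\phi$ gives
\[
|H(\Pi(\phi))-H(\phi)|\lesssim2^N2^{-2N},
\]
which is the second estimate. For $2\le k\le N$ we have $2k\rho^2/b^2\le1/8$, and the Schwarz lemma also gives
\[
\|\Delta_k(\phi)\|\le2\rho\,(2k\rho^2/b^2)^k\lesssim k^28^{-k}\rho^5 .
\]
Summing over $k$ and using $\Delta_1=Y+O(\rho^5)$, we obtain the first estimate.
\end{proof}

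\end{document}
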